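\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\bm}{\mathbf m}
\newcommand{\bt}{\mathbf t}

\begin{document}

\begin{abstract}
We prove that a self-similar measure on the line with algebraic parameters and at least two multiplicatively independent contraction ratios is absolutely continuous whenever its random walk entropy exceeds its Lyapunov exponent. The threshold is sharp, and exact overlaps are allowed. For example, the measure generated by $2x/3$ and $2x/5+1$ with equal weights is absolutely continuous. The proof writes the measure as an average of random convolutions and assigns an energy to each frequency. An annealed estimate shows that a thin convolution factor decays exponentially in this energy. A quenched estimate shows that the Fourier mass of the other factor grows subexponentially in it. As an application, the corresponding self-similar sets have positive Lebesgue measure when there are no exact overlaps and the similarity dimension exceeds one.
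\end{abstract}

\title[Inhomogeneous self-similar measures]{Absolute continuity of inhomogeneous self-similar measures with algebraic parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Absolute continuity of self-similar measures}
Let $\Phi$ be a finite family of maps $f_i(x)=r_ix+t_i$ of $\R$ with $0<|r_i|<1$, and let $(p_i)$ be a positive probability vector. The self-similar measure $\mu$ is the unique probability measure satisfying
\[
\mu=\sum_i p_i\,(f_i)_*\mu .
\]
It is either singular or absolutely continuous, and a central problem of fractal geometry is to decide which. The relevant quantities are the Lyapunov exponent and the random walk entropy,
\[
\chi=-\sum_i p_i\log|r_i|,\qquad
h=\lim_{n\to\infty}\frac1nH(f_{i_1}\circ\dots\circ f_{i_n}),
\]
where $i_1,i_2,\dots$ are independent with law $(p_i)$ and $H$ is Shannon entropy. The dimension of $\mu$ is at most $h/\chi$, so $\mu$ is singular when $h<\chi$.

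Hochman \cite{Ho14} proved that $\dim\mu=\min\{1,h/\chi\}$ for algebraic parameters without exact overlaps, and a recent preprint \cite{OA} gives this formula in general. He also conjectured that $h>\chi$ implies absolute continuity in the absence of exact overlaps; see the account in \cite{Alg26}. Simon and V\'ag\'o \cite{SV19} found counterexamples by a Baire category argument, which leaves the question open for algebraic parameters.

Much is known for typical parameters. Solomyak \cite{So95} proved absolute continuity for almost every Bernoulli convolution in the overlapping range, and Shmerkin \cite{Sh14} showed that the exceptions have dimension zero. Saglietti, Shmerkin and Solomyak \cite{SSS18} treated almost every choice of unequal ratios. These results do not decide any given system.

For Bernoulli convolutions, explicit examples are due to Garsia \cite{Ga62} and Varj\'u \cite{Va19}. Two recent preprints reach the sharp threshold for rational parameters \cite{Rat26} and for algebraic parameters outside the Salem case \cite{Alg26}. For unequal ratios, Kittle and Kogler \cite{KK24} obtained explicit examples from a criterion that requires $h/\chi$ to be sufficiently large.

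In this paper we prove absolute continuity throughout the range $h>\chi$ for every algebraic system whose ratios are not all powers of one number, up to sign.

\subsection{Setting and main results}
\begin{definition}
The system $\Phi$ is \emph{algebraic} if all $r_i$ and $t_i$ are algebraic numbers. It is \emph{incommensurable} if $\log|r_i|/\log|r_j|\notin\Q$ for some $i,j$. It has \emph{no exact overlaps} if distinct words of equal length define distinct compositions.
\end{definition}

\begin{theorem}\label{main}
Let $\Phi$ be algebraic and incommensurable. If $h>\chi$, then $\mu$ is absolutely continuous.
\end{theorem}

By \cite{KK26}, the density then lies in $L^p$ for some $p>1$. Without exact overlaps, the hypothesis is an explicit inequality.

\begin{corollary}[Measures and sets without exact overlaps]\label{cor}
Let $\Phi$ be algebraic and incommensurable, with no exact overlaps.
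\begin{enumerate}
\item If $\sum_ip_i\log(|r_i|/p_i)>0$, then $\mu$ is absolutely continuous.
\item If $\sum_i|r_i|>1$, then the attractor of $\Phi$ has positive Lebesgue measure.
\end{enumerate}
\end{corollary}

We do not treat commensurable systems or the critical case $h=\chi$.

\subsection{Contributions and relation to previous work}
We disintegrate $\mu$ into random convolutions, as in \cite{GSSY16,SSS18}. Following \cite{Sh14}, we split each of them into a factor of full dimension and a thin factor. Full dimension controls frequencies of size $e^n$ up to a loss $e^{o(n)}$. For typical parameters, power Fourier decay of the thin factor absorbs this loss. No such decay is known for a general algebraic system.

We replace the loss $e^{o(n)}$ by $e^{o(A)}$, where the energy $A$ measures how often the orbit of the frequency stays away from a lattice. Coding frequencies by rounding errors goes back to Erd\H os and Kahane; see \cite{PSS00}. The closest precedent is \cite{Rat26}, where a loss exponential in the length is replaced by one exponential in the number of rounding errors, for a single rational ratio.

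Two estimates make this possible for random ratios. The annealed estimate, Theorem~\ref{annealed}, uses the random walk formed by the ratios at all places of a number field. It shows that a long stretch without rounding errors costs, on average, a multiple of the logarithm of its length. This is where incommensurability enters. Random walks of ratios were used to prove Fourier decay in \cite{LS22,VY22}.

The quenched estimate, Theorem~\ref{quenched}, shows that frequencies of energy $A$ can branch substantially on only $O(A)$ scales. It uses conditionally independent resampling, as in Tao's entropy version of the Balog--Szemer\'edi--Gowers lemma \cite{Ta10}. The dimension input, Lemma~\ref{full}, is a variant of results in \cite{Ho14,SSS18}. We prove the form we need by Hochman's method.

Section~\ref{sec:ex} gives examples. Section~\ref{sec:pre} introduces the random model and the energy. Sections~\ref{sec:ann} and~\ref{sec:que} prove the two estimates, with one lemma postponed to Section~\ref{sec:aux}. Section~\ref{sec:end} deduces the main results.

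\section{Systems of two rational maps}\label{sec:ex}

\begin{proposition}
Let $r_1,r_2\in(0,1)$ be multiplicatively independent rationals whose numerators, in lowest terms, have a common prime factor. Let $\mu$ be generated by $r_1x$ and $r_2x+1$ with equal weights. Then $\mu$ is absolutely continuous if and only if $r_1r_2>1/4$.
\end{proposition}
\begin{proof}
Let $\ell$ be the common prime. The two maps send $\mathbb Z_\ell$ injectively into the disjoint sets $\ell\mathbb Z_\ell$ and $1+\ell\mathbb Z_\ell$. So there are no exact overlaps, and $h=\log2$. Also $\chi=-\frac12\log(r_1r_2)$, and $r_1r_2\ne1/4$ because $\ell$ divides its numerator. Apply Theorem~\ref{main} and the bound $\dim\mu\le h/\chi$.
\end{proof}

This covers $(r_1,r_2)=(2/3,2/5)$, for which $h/\chi<1.05$.

\section{Preliminaries}\label{sec:pre}
From now on $\Phi$ satisfies the hypotheses of Theorem~\ref{main}. Conjugating by a translation, we assume $t_1=0$. The letters $c,C$ denote positive constants that depend only on the system and on choices made once and for all. They never depend on $\varepsilon$ or on parameters chosen after $\varepsilon$.

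\subsection{Entropy and concentration}
For a bounded random variable $X$, let $H(X;r)$ be the entropy of its \emph{$r$-cell}, the dyadic interval of length in $(r/2,r]$ containing $X$. For $r\le r'$ put $H(X;r|r')=H(X;r)-H(X;r')$. This is a conditional entropy, so further conditioning decreases it on average. For independent $X,Y$,
\begin{equation}\label{E1}
0\le H(X;r|r')\le\log(r'/r)+C,\qquad H(X+Y;r|r')\ge H(X;r|r')-C.
\end{equation}
If $X_1,\dots,X_k$ are independent copies of $X$, independent of $Y$, the Kaimanovich--Vershik inequality (see \cite{Ho14}) gives
\begin{equation}\label{KV}
H(Y+X_1+\dots+X_k;r)-H(Y;r)\le k\bigl(H(Y+X;r)-H(Y;r)\bigr)+Ck.
\end{equation}
Let $Q(X;r)=\sup_x\P(x\le X\le x+r)$. For any independent $X_i$, the Kolmogorov--Rogozin inequality \cite{Es66} states that
\begin{equation}\label{KR}
Q\Bigl(\sum_iX_i;r\Bigr)\le C\Bigl(\sum_i\bigl(1-Q(X_i;r)\bigr)\Bigr)^{-1/2}.
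\end{equation}
An interval of length $r$ meets at most three $r$-cells. So if $X$ lies in an interval of length $\Lambda r$, then
\begin{equation}\label{EQ}
H(X;r)\le2+\bigl(1-Q(X;r)\bigr)\log(2\Lambda+2).
\end{equation}

\subsection{A random model}
Let $F\subset\R$ be the number field generated by the $r_i$, and let $\cV$ be the $F$-span of the $t_i$. Since $h>0$, we have $\cV\ne0$.

\begin{lemma}\label{model}
There are an integer $N$, a $\Q$-basis $\tau_1,\dots,\tau_D$ of $\cV$, and i.i.d.\ finitely valued triples $(\lambda_k,\eta_k,x_k)\in F\times\{0,1\}\times\cV$, $k\ge0$, with the following properties. Put
\[
\rho_k=\lambda_0\cdots\lambda_{k-1},\quad \omega=(\lambda_k,\eta_k)_{k\ge0},\quad Y(I)=\sum_{k\in I}\rho_kx_k,\quad \chi_0=N\chi .
\]
\begin{enumerate}
\item $\lambda_0$ has the law of $r_{i_1}\cdots r_{i_N}$, and $\P(\eta_0=1)>0$.
\item $\mu$ is the law of $Y[0,\infty)+\sum_k\rho_k\eta_k\sum_i\beta_{k,i}\tau_i$, where the $\beta_{k,i}$ are fair bits, independent of each other and of the triples.
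\item $H(Y[0,n)\mid\omega)\ge(\chi_0+1)n$ for all $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The maps $f_1f_j$ and $f_jf_1$ differ by the constant $(1-r_1)t_j$. Consider the $2^D$ words $u_1\sigma_1\cdots u_D\sigma_D$, where the $u_i$ are fixed words and $\sigma_i\in\{1j_i,j_i1\}$. They have equal ratios and equal probabilities. Their translations are $x_*+\sum_i\beta_i\tau_i$ with $\beta_i\in\{0,1\}$, where $\tau_i$ is $(1-r_1)t_{j_i}$ times the ratio of the word preceding $\sigma_i$. Products of the ratios span $F$ over $\Q$. We can therefore choose $u_i,j_i$ successively so that the $\tau_i$ form a basis of $\cV$.

Pad these words with $1$'s to length $N$, and cut $i_1i_2\cdots$ into words of length $N$. Let $\lambda_k$ be the ratio of the $k$th word. If it is one of the special words, put $\eta_k=1$ and $x_k=x_*$. Otherwise put $\eta_k=0$ and let $x_k$ be its translation. This gives (1) and (2). The first $nN$ maps have a composition of entropy at least $nNh$, and $(\lambda_0,\eta_0)$ takes at most $N^C$ values. Hence $H(Y[0,n)\mid\omega)\ge n(Nh-C\log N-D\log2)$, which gives (3) for large $N$.
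\end{proof}

Write $H_\omega$ for entropy under the conditional law given $\omega$.

\begin{lemma}\label{full}
We have $\E H_\omega(Y[0,n);|\rho_n|)=\chi_0n+o(n)$.
\end{lemma}
\begin{proof}
The quantity $e_n=H_\omega(Y[0,\infty);|\rho_n|)$ differs from $H_\omega(Y[0,n);|\rho_n|)$ by $O(1)$. By \eqref{E1} it is superadditive up to a constant. By Kingman's theorem, $e_n/n$ converges in $L^1$ to a constant $e_*\le\chi_0$. Suppose that $e_*<\chi_0$.

\emph{Step 1.} Let $H(X;r|r')\ge3$ and $r'/r\le\Lambda$, and let $S_k$ be a sum of $k$ independent copies of $X$. Condition on their $r'$-cells. By \eqref{EQ}, the sum on the right of \eqref{KR} is at least $c_\Lambda k$, except with exponentially small probability. The conditional variance of $S_k$ is at most $kr'^2$. Thus $H(S_k;r|\sqrt k\,r')\ge\frac12\log k-C_\Lambda$. By \eqref{E1},
\begin{equation}\label{sat}
H(S_k;u|u')\ge\log(u'/u)-C_\Lambda\qquad(r\le u\le u'\le\sqrt k\,r').
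\end{equation}

\emph{Step 2.} By Liouville's inequality, distinct values of $Y[0,n)$ are $e^{-Cn}$-separated. So they lie in distinct $|\rho_{n'}|$-cells, where $n'$ is a fixed multiple of $n$. Let $X$ have the law of $Y[0,n)$ given $\omega$ and its $|\rho_n|$-cell. Lemma~\ref{model}(3) gives $\E H(X;|\rho_{n'}|)\ge n-o(n)$.

Associate to a time interval $[a,b)$ the range of scales from $|\rho_b|$ to $|\rho_a|$. Divide $[n,n')$ into pieces of a large constant length. In expectation, a fraction at least $c$ of the pieces carry entropy at least $3$ for $X$. Now group the pieces into intervals of length $m$, and take $k$ large in terms of $m$. Call such an interval \emph{saturated} if the next one contains a piece of entropy at least $3$.

Let $Y'=Y[n,\infty)$. By \eqref{E1}, the entropy of $Y'+S_k$ on $[a,a+m)$ is at least $e_m-C$, with $e_m$ evaluated at the $a$th shift of $\omega$. On a saturated interval it is at least $\log|\rho_a/\rho_{a+m}|-C$, by \eqref{sat}. After division by $m$, these bounds converge in $L^1$ to $e_*$ and $\chi_0$. For $m$ large and fixed, and $n\to\infty$, it follows that
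\[
\E H(Y'+S_k;|\rho_{n'}|)\ge(n'-n)\bigl(e_*+c(\chi_0-e_*)\bigr).
\]
On the other hand, $\E H(Y';|\rho_{n'}|)=(n'-n)e_*+o(n)$ and $\E H(Y'+X;|\rho_{n'}|)\le\E(e_{n'}-e_n)+C$. So \eqref{KV} bounds the left side by $(n'-n)e_*+o(n)$, a contradiction.
\end{proof}

We next convert this into a Fourier bound by conditioning on slightly more. We attach to each interval $[js_0,(j+1)s_0)$ a \emph{label}, a fixed function of the triples in that interval. The \emph{environment} consists of $\omega$ and all the labels. For an interval $I=[a,b)$ with endpoints in $s_0\mathbb Z$, let $\nu_I$ be the law of $Y(I)$ given the environment. Let $\nu=\nu_{[0,\infty)}$. Given the environment, the variables $Y(I)$ for disjoint $I$ are independent. With $\widehat\nu(\xi)=\int e^{2\pi i\xi x}d\nu(x)$ and $R_k=1/|\rho_k|$, define
\[
\kappa(I)=\log\Bigl(2\sup_\Xi\sum_{\xi\in\Xi}|\widehat\nu_I(\xi)|^2\Bigr)>0,
\]
where $\Xi$ ranges over the $R_a$-separated sets of diameter at most $R_b$.

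\begin{lemma}\label{labels}
For each $\varepsilon>0$ there are a power of two $s_0$, a choice of labels, and $\varepsilon'>0$ such that every dyadic interval $B$ of length $s\ge s_0$ satisfies
\[
\E\exp\bigl(\varepsilon'(\kappa(B)-2\varepsilon s)^+\bigr)\le2.
\]
\end{lemma}
\begin{proof}
Let $Y=Y[0,s_0)$ and $\Lambda=R_{s_0}$. Let $p(Y)$ be the probability, given $\omega$, of the $1/\Lambda$-cell of $Y$. Use the label $\alpha=\lceil\log^+(\Lambda p(Y))\rceil$. There are at most $C\Lambda$ cells, so
\[
\E\alpha\le\E[\log\Lambda-H_\omega(Y;1/\Lambda)]+C=o(s_0)
\]
by Lemma~\ref{full}. Given $(\omega,\alpha)$, each cell has mass at most $\Theta/\Lambda$, where $\Theta=e^\alpha/\P(\alpha\mid\omega)$. Since $\alpha$ takes $O(s_0)$ values, $\E\log\Theta=o(s_0)$.

Apply Plancherel's theorem after modulating and convolving with a bump of width $c/\Lambda$. This shows that $\widehat\nu_{[0,s_0)}$ and its derivative have squared $L^2$ norm at most $C\Theta$ on every interval of length $\Lambda+2$. Sobolev's inequality on unit intervals gives $\kappa[0,s_0)\le\log\Theta+C$. Thus $\E\kappa[0,s_0)\le\varepsilon s_0$ for large $s_0$.

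Finally, $\kappa[a,b)\le\kappa[a,k)+\kappa[k,b)$: cut $\Xi$ by intervals of length $R_k$, and treat the even and odd intervals separately. So $\kappa(B)$ is at most a sum of $s/s_0$ bounded i.i.d.\ variables of mean at most $\varepsilon s_0$. Hence $\E e^{\varepsilon'(\kappa(B)-2\varepsilon s)}\le1$ for small $\varepsilon'$.
\end{proof}

\subsection{Algebraic coding of frequencies}
Let $\mathcal O$ be the ring of integers of $F$. Choose an $F$-basis $e_1,\dots,e_d$ of $\cV$. Multiplying it by an integer, we arrange that $\alpha e_j\in\sum_i\mathbb Z\tau_i$ for all $\alpha$ in the trace dual of $\mathcal O$. Fix a small $c_0>0$.

\begin{definition}
A real number $y$ is \emph{resonant} if there is $u\in\mathcal O^d$ such that $|u_j-ye_j|\le c_0$ and $|\sigma(u_j)|\le c_0$ for all $j$ and all non-identity embeddings $\sigma$ of $F$.
\end{definition}

Let $\mathcal S$ consist of the archimedean places of $F$ and the finite places at which some $r_i$ is not a unit. Normalize the absolute values $\|\cdot\|_w$ so that the product formula holds. Let $w_0$ be the place given by $F\subset\R$.

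\begin{lemma}\label{coding}
There are a number field $K\supset F$, an absolute value $|\cdot|_v$ on $K$, a Borel map $z:\R\to K$ and an $F$-linear map $\psi:K\to\R$ such that:
\begin{enumerate}
\item $\chi_*:=-\E\log|\lambda_0|_v>0$, and $|z(y)|_v\le C$;
\item $|\psi z(y)-y|\le C$, and $z$ takes at most $C$ values on any unit interval;
\item $z(y)=0$ for $|y|\le c_1:=c_0/\max_j|e_j|$;
\item for each value $\lambda$ of $\lambda_0$, the difference $z(\lambda y)-\lambda z(y)$ lies in a fixed finite set, and it vanishes if $y$ and $\lambda y$ are resonant.
\end{enumerate}
Moreover, $\prod_i\cos^2(\pi y\tau_i)\le1-c$ whenever $y$ is not resonant.
\end{lemma}
\begin{proof}
Since $\mathcal O$ is a lattice in $F\otimes\R$, every $y$ has a $u(y)\in\mathcal O^d$ satisfying the inequalities of the definition with $C$ in place of $c_0$. For resonant $y$ we take the unique $u$ that satisfies them with $c_0$. The vector $u(\lambda y)-\lambda u(y)$ has bounded denominators and bounded conjugates. If $y$ and $\lambda y$ are resonant, its conjugates are $O(c_0)$, so it vanishes.

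If $d\ge2$, take $K=F(e_1,e_2)\subset\R$ with the usual absolute value, and $z=u_1e_2-u_2e_1$. Choose $\psi$ with $\psi(e_1)=0$ and $\psi(e_2)=1/e_1$.

If $d=1$, take $K=F$, $z=u_1$ and $\psi(z)=z/e_1$. It remains to find $v$. Put $\chi_w=-\E\log\|\lambda_0\|_w$, so that $\sum_{\mathcal S}\chi_w=0$. A fixed integer multiple of $Y[0,n)/e_1$ is integral outside $\mathcal S$. With probability tending to one, its size at each $w\in\mathcal S$ is at most $\exp(n(-\chi_w)^++o(n))$. The number of elements of $F$ satisfying these bounds is at most $C$ times their product. Lemma~\ref{model}(3) therefore gives $\chi_0+1\le\sum_w(-\chi_w)^+=\sum_w\chi_w^+$. As $\chi_{w_0}=\chi_0$, some $v\ne w_0$ has $\chi_v>0$.

For the last assertion, suppose each $y\tau_i$ is within $c$ of an integer $N_i$. Let $\phi:\cV\to\Q$ be linear with $\phi(\tau_i)=N_i$. Define $u_j\in F$ by $\operatorname{Tr}(\alpha u_j)=\phi(\alpha e_j)$ for all $\alpha\in F$. Then $u_j\in\mathcal O$, and $\operatorname{Tr}(\alpha u_j)=\alpha ye_j+O(c)$ for $\alpha$ in a fixed basis of $F$. For small $c$, this makes $y$ resonant.
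\end{proof}

For $\xi\in\R$ and $a\le b$ put
\[
\Gamma_k=z(\xi\rho_k)/\rho_k,\qquad \Delta[a,b)=\Gamma_b-\Gamma_a,\qquad \delta_k=1/|\rho_k|_v .
\]
Then
\begin{equation}\label{Gamma}
\psi\Gamma_k=\xi+O(R_k),\qquad |\Gamma_k|_v\le C\delta_k .
\end{equation}
Given $\omega$, each of $\Gamma_k$ and the $R_k$-cell of $\xi$ determines the other up to $C$ possibilities.

Let $x$ be a signed sum of at most $2^{b-a+2}$ values of $\Delta[a,b)$, all for the same $\omega$. By Lemma~\ref{coding}(4), $\rho_ax$ has height at most $e^{C(b-a)}$. Liouville's inequality gives
\begin{equation}\label{Liou}
x=0\quad\text{or}\quad|x|_v\ge e^{-C(b-a)}\delta_a .
\end{equation}

\subsection{The energy function}
Let $n=n(\xi)$ be the least $k\ge0$ with $|\xi\rho_k|\le c_1$, and let
\[
Z=Z(\xi)=\{k\ge0:\ \xi\rho_k\text{ is not resonant}\}\subset[0,n).
\]
Let $n_j$ be the number of dyadic intervals of length $2^j$ that meet $Z$. Define
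\[
A(\xi)=\sum_{0\le j\le\lceil\log_2n\rceil}n_j,\qquad
G(\xi)=\prod_{k:\,\eta_k=1}\ \prod_{i=1}^D\cos^2(\pi\xi\rho_k\tau_i),
\]
with $A=0$ if $n=0$. Both functions depend on $\omega$. We call $A(\xi)$ the \emph{energy} of $\xi$.

\begin{theorem}[Annealed estimate]\label{annealed}
There is $\theta>0$ such that $\sup_\xi\E[G(\xi)e^{\theta A(\xi)}]<\infty$.
\end{theorem}

\begin{theorem}[Quenched estimate]\label{quenched}
Let $\theta>0$, and use the labels of Lemma~\ref{labels} with $\varepsilon$ sufficiently small. For almost every environment,
\[
\int_\R|\widehat\nu(\xi)|^2e^{-\theta A(\xi)}\,d\xi<\infty .
\]
\end{theorem}

\section{Proof of the annealed estimate}\label{sec:ann}

\subsection{The random walk of the ratios}
Consider the random walk $X_k=(\log\|\rho_k\|_w)_{w\in\mathcal S}$, with mean step $\bm$. We use the sup norm and the coordinatewise order on $\R^{\mathcal S}$. The coordinates of $X_k$ sum to zero and $\bm_{w_0}<0$, so $\bm_{w_*}>0$ for some place $w_*$. By the $S$-unit theorem, the steps lie in a discrete subgroup. By incommensurability, they span a space of dimension at least two.

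\begin{lemma}\label{walk}
Let $\Pi$ be a $\sigma$-separated subset of a hyperplane $\{x_{w_*}=\mathrm{const}\}$. If $\varrho\ge L^{1/4}$ and $\sigma\le L^{1/2}$, then
\[
\P\bigl(\operatorname{dist}(X_k,\Pi)\le\varrho\text{ for some }k\in[L,L^2]\bigr)\le C\varrho/\sigma .
\]
\end{lemma}
\begin{proof}
We may assume that $\varrho/\sigma$ is small. Choose two possible steps whose difference $\mathbf d$ is not parallel to $\bm$. Then $|p\mathbf d+q\bm|\ge2c_2(|p|+|q|)$ for some $c_2>0$ and all $p,q\in\R$. By Hoeffding's inequality, except with probability $CL^4e^{-c\varrho}$,
\begin{equation}\label{typ}
|X_k-X_{k'}-(k-k')\bm|\le c_2|k-k'|+\varrho\qquad(L\le k,k'\le L^2).
\end{equation}
Condition on the set of times before $L$ at which one of the two steps is used, and on all other steps. For $k\ge L$ we then have $X_k=X_k^0+T\mathbf d$, with $X_k^0$ fixed and $T$ binomial. Except with probability $Ce^{-cL}$, the variance of $T$ is at least $cL$.

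Assume \eqref{typ}. Suppose that values $T,T'$ with $|T-T'|\le c\sigma$ both produce hits, at times $k,k'$. The $w_*$-coordinate gives $|k-k'|\le C(|T-T'|+\varrho)$. For small $c$, the two hits are therefore near the same point of $\Pi$. Hence
\[
|(T-T')\mathbf d+(k-k')\bm|\le c_2|k-k'|+3\varrho,
\]
and so $|T-T'|\le C\varrho$. Each interval of length $c\sigma$ thus contains at most $C\varrho$ values that produce a hit. The law of $T$ is unimodal with atoms at most $C/\sigma$, which proves the lemma.
\end{proof}

Fix $\xi$. For $\gamma\in F^d$ integral outside $\mathcal S$, the vector $u=\gamma\rho_k$ witnesses the resonance of $\xi\rho_k$ exactly when $X_k\le\bt(\gamma)$. Here
\[
\bt_w(\gamma)=\log c_w-\log\max_j\|\gamma_j-\mathbf 1_{w=w_0}\,\xi e_j\|_w\in(-\infty,\infty],
\]
and $c_w$ equals $c_0$, $c_0^2$ or $1$ at real, complex or finite places. For $\gamma\ne\gamma'$, apply the product formula to a nonzero coordinate of $\gamma-\gamma'$. This gives
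\begin{equation}\label{disj}
\sum_w\min\{\bt_w(\gamma),\bt_w(\gamma')\}\le[F:\Q]\log(2c_0)<0.
\end{equation}
For small $c_0$, the walk therefore cannot pass from one region $\{x\le\bt(\gamma)\}$ to another in a single step.

A \emph{run} $g$ is a maximal interval of times outside $Z$. It has a length $|g|$ and a single vector $\gamma$. The last run is $[n,\infty)$, and it has $\gamma=0$.

\subsection{The cost of a run}
Fix a small constant $\epsilon_0>0$. For $\sigma>0$, let $\Pi(\gamma,\sigma)$ be the set of points $x=\min\{\bt(\gamma),\bt(\gamma')\}$, with $\gamma'\ne\gamma$, such that
\[
\sum_wx_w\ge-\epsilon_0\sigma,\qquad \bt_{w_*}(\gamma')\ge x_{w_*}+\bm_{w_*}\sigma/2 .
\]
The second condition forces $x_{w_*}=\bt_{w_*}(\gamma)$. The set $\Pi(\gamma,\sigma)$ is also $\epsilon_0\sigma$-separated. Indeed, two closer points, arising from $\gamma'\ne\gamma''$, would give
\[
\sum_w\min\{\bt_w(\gamma'),\bt_w(\gamma'')\}\ge\bm_{w_*}\sigma/2-(|\mathcal S|+1)\epsilon_0\sigma>0,
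\]
contrary to \eqref{disj}.

For a power of two $j$, a finite run has \emph{class} $j$ if $2^{4j}\le|g|<2^{8j}$. For this class put
\[
L_p=2^{j(1+p/16)}\quad(0\le p\le16),\qquad \varrho_p=2^{1+j/32}L_p,\quad \sigma_p=\lfloor L_{p+1}/2\rfloor\quad(0\le p<16).
\]
Let $g$ start at time $k$ and have vector $\gamma$. Its \emph{cost} $J(g)$ is the largest of the following three numbers. Each is taken to be zero when its condition fails.
\begin{enumerate}
\item[(J1)] $\log_2|g|$, if $k\ge1$ and $X_{k-1,w}>\bt_w(\gamma)$ for some $w$ with $\bm_w\ge0$.
\item[(J2)] $\log_2l$, for the largest $l<|g|$ with $|X_{k+l}-X_k-l\bm|>\epsilon_0l$.
\item[(J3)] $\log_2|g|$, if $g$ has a class and $\operatorname{dist}(X_{k+|g|},\Pi(\gamma,\sigma_p))\le C_1\varrho_p$ for some $p$.
\end{enumerate}
Here $C_1$ is a large constant. Neither (J1) nor (J3) applies to the last run. The cost is known when the run ends, and
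\begin{equation}\label{tail}
\P\bigl(J(g)>x\mid\text{the past at time }k\bigr)\le Ce^{-cx}.
\end{equation}
For (J1), the $w$-coordinate is a nonconstant walk of nonnegative mean that starts within $O(1)$ of a barrier. It stays below the barrier for $l$ steps with probability $O(l^{-1/2})$. For (J2), use Hoeffding's inequality. For (J3), Lemma~\ref{walk} with $L=2^{4j}$ bounds the probability in class $j$ by $C2^{-j/32}$.

\begin{lemma}\label{charge}
We have $A(\xi)\le C\bigl(1+|Z|+\sum_gJ(g)\bigr)$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the sum of $\log_2|g|$ over the finite runs. Covering $Z$ gives $n_i\le C(1+\sum\min\{1,2^{-i}l\})$, where $l$ ranges over the gaps between consecutive points of $Z$. Also $\log n\le C(1+|Z|+\Sigma)$. Summing over $i$ yields $A\le C(1+|Z|+\Sigma)$. It remains to bound $\Sigma$.

\emph{Step 1.} Let $g$ have class $j$, with $j$ large. Its \emph{stretch} is the time from the end of $g$ to the start of the next run of length at least $2^{2j}$. We claim that one of the following holds:
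\begin{enumerate}
\item[(a)] the stretch contains at least $16$ runs with lengths in $[2^j,2^{2j})$;
\item[(b)] the stretch contains at least $2^{j/32}$ points of $Z$;
\item[(c)] $g$, or a run in the stretch, or the run that ends it, has cost at least $j$.
\end{enumerate}
Suppose that all three fail. By (a), there is $p$ such that no run in the stretch has length in $[L_p,L_{p+1})$. Let $g'$ be the first run after $g$ of length at least $L_{p+1}$. By (b), it starts within $\varrho_p$ of the end of $g$. Let $\gamma,\gamma'$ be the vectors of $g,g'$.

Suppose $\gamma=\gamma'$. By (J2), each coordinate with $\bm_w<0$ is at least $c|g|$ below $\bt_w(\gamma)$ at the end of $g$. It is still below just before $g'$ starts. So (J1) applies to $g'$, a contradiction.

Suppose $\gamma\ne\gamma'$. Let $x=\min\{\bt(\gamma),\bt(\gamma')\}$, and let $X$ be the first position after $g$. Then $X_w\le x_w+C\varrho_p$ for all $w$, while $\sum x_w<0=\sum X_w$. Hence $|X-x|\le C\varrho_p$. By (J2) for $g'$, the position $\sigma_p$ steps into $g'$ has $w_*$-coordinate at least $x_{w_*}+\bm_{w_*}\sigma_p/2$. Thus $x\in\Pi(\gamma,\sigma_p)$, and (J3) applies to $g$. This contradiction proves the claim.

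\emph{Step 2.} Runs of the same class have disjoint stretches, and a run of class $j$ contributes less than $8j$ to $\Sigma$. The ranges $[2^j,2^{2j})$ are disjoint for different classes. So the runs of type (a) contribute at most $\Sigma/2$. Those of type (b) contribute at most $\sum_j8j2^{-j/32}|Z|\le C|Z|$. In (c), a run of cost $J$ is used at most twice for each power of two $j\le J$. These runs contribute at most $32\sum_gJ(g)$. The remaining runs have bounded length and contribute at most $C(1+|Z|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{annealed}]
By Lemma~\ref{coding}, $G\le\prod_{k\in Z}(1-c\eta_k)$. Reveal $\omega$ in stages, each stage being a run or a single time in $Z$, and consider
\[
\prod_{k\in Z}(1-c\eta_k)e^{\theta'}\ \prod_ge^{\theta'J(g)} .
\]
A time in $Z$ contributes a factor of conditional mean at most $(1-c)e^{\theta'}$. By \eqref{tail}, a run contributes at most $1+C\theta'$. Every run, except possibly the first, follows a time in $Z$. Choose $\theta'$ with $(1-c)e^{\theta'}(1+C\theta')\le1$. Successive conditioning and Fatou's lemma bound the expectation of the product by $1+C\theta'$. Now apply Lemma~\ref{charge}.
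\end{proof}

\section{Proof of the quenched estimate}\label{sec:que}

\subsection{Regular intervals}
Fix an integer $P$ that is large in terms of $\chi_*$, the constants in \eqref{Gamma} and \eqref{Liou}, and the bound on $|\log|\lambda_0|_v|$. A dyadic interval $I=[a,b)$ of length $L$ is \emph{initial} if $a<P^2L$. Otherwise it is \emph{regular} if
\begin{equation}\label{reg}
\delta_{a-PL}\le e^{-\chi_*PL/2}\delta_a\quad\text{and}\quad\delta_{a-P^2L}\le e^{-\chi_*P^2L/2}\delta_a,
\end{equation}
and \emph{irregular} if not. Put $I^*=[a-PL,a-L]$.

For large $L$, irregularity has probability at most $e^{-cL}$, and it depends only on $\omega$ in $[a-P^2L,a)$. Let $\mathcal A$ be a fixed family of dyadic intervals of length $L$. H\"older's inequality over $P^2$ residue classes gives
\begin{equation}\label{irr}
\E\exp\bigl(cL\,\#\{I\in\mathcal A\text{ irregular}\}\bigr)\le2^{|\mathcal A|}.
\end{equation}

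\begin{lemma}\label{rigid}
\begin{enumerate}
\item Fix $\omega$ and $I$. Consider the $\xi$ for which $Z\cap I=\emptyset$, or for which $I$ is regular and $Z\cap I^*=\emptyset$. Among them, $\Gamma_b$ determines $\Gamma_a$ up to $C$ possibilities.
\item Almost surely, $A(\xi)\ge c(\log n(\xi))^2$ whenever $n(\xi)$ is sufficiently large.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In the first case $\Gamma_a=\Gamma_{b-1}$. In the second, $\Gamma_{a-L}=\Gamma_{a-PL}$, so $|\Gamma_{a-L}|_v\le C\delta_{a-PL}$. Two such frequencies with the same $\Gamma_b$ have the same $\Gamma_{a-L}$, by \eqref{reg} and by \eqref{Liou} on $[a-L,b)$. This determines $\xi$ up to $O(R_a)$.

(2) By the Borel--Cantelli lemma, $\delta_{n-Pl}\le e^{-\chi_*Pl/2}\delta_n$ for all large $n$ and all $l\in[\sqrt n,n/P]$. If $n=n(\xi)$, then $\Gamma_n=0$ and $\Gamma_{n-l}\ne0$. By \eqref{Gamma} and \eqref{Liou}, $\Gamma_{n-l}\ne\Gamma_{n-Pl}$. So $Z$ meets $[n-Pl,n-l]$. Taking $l=(2P)^i\lceil\sqrt n\rceil$ gives $n_j\ge c\log n$ for all $2^j\le\sqrt n$.
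\end{proof}

\subsection{Codes for frequencies}
Let $s_0,\varepsilon'$ be as in Lemma~\ref{labels}, and take $\varepsilon_1$ much smaller than $\varepsilon$ and $\varepsilon\varepsilon'$. Choose $\lceil1/\varepsilon_1\rceil$ pairs of powers of two
\[
s_1<\ell_1<s_2<\ell_2<\cdots,
\]
with $s_1\ge s_0$ large and $\ell_i=\ell(s_i)$. The function $\ell(\cdot)$ is specified in Section~\ref{sec:aux}.

Let $\xi$ have $n(\xi)=n$ large and $A(\xi)=M$. Select the first pair $(s,\ell)$ for which
\begin{equation}\label{range}
\sum_{s\le2^j\le\ell}n_j\le\varepsilon_1M .
\end{equation}
Build a binary tree $T$ of dyadic intervals with root $[0,2^{\lceil\log_2n\rceil})$. A node $I$ is split exactly when it is longer than $\ell$, it meets $Z$, and either it is not regular or $I^*$ meets $Z$. Leaves of length $\ell$ are \emph{short}. Lemma~\ref{rigid}(1) applies to all other leaves.

A \emph{block} is a dyadic interval $B=[a_B,b_B)$ of length $s$. Let $\mathcal N$ be the union of the short leaves and of the dyadic intervals of length $\ell$ just before them, within $[0,\infty)$. Let $\cB$ be the set of blocks in $\mathcal N$ whose closure meets $Z$. Then $\Delta(B)=0$ for all other blocks in $\mathcal N$. The \emph{code} of $\xi$ is $(s,T,\cB)$.

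\begin{lemma}\label{codes}
Almost surely the following holds for all large $n$ and all $M$. The frequencies with $n(\xi)=n$ and $A(\xi)=M$ have at most $e^{C\varepsilon_1M}$ codes, and each of these codes satisfies:
\begin{enumerate}
\item $|T|+|\cB|\le C\varepsilon_1M$;
\item $\sum_{B\in\cB}(\kappa(B)-2\varepsilon s)^+\le\varepsilon M$;
\item for each power of two $L\in[s,\ell]$, the non-regular dyadic intervals of length $L$ that contain a block of $\cB$ have total length at most $CM$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{rigid}(2), we may assume $M\ge c(\log n)^2$.

\emph{Step 1.} We count the $I$ longer than $\ell$ such that both $I$ and $I^*$ meet $Z$. Let $Z_0=Z$, and let $Z_j$ be a maximal $2^j$-separated subset of $Z_{j-1}$. If $|I|=2^j$, then $Z_{j-3}$ has two distinct points near $I$, at distance at most $(P+2)2^j$. One of them is missing from $Z_{j+j_0}$, where $2^{j_0}>P+2$. So there are at most $C(|Z_{j-3}|-|Z_{j+j_0}|)$ such $I$ of length $2^j$. The sum over $j$ telescopes, and is at most $Cn_{\log_2\ell}\le C\varepsilon_1M$.

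\emph{Step 2.} For a fixed tree $T$ with nodes of length at least $\ell_1$, let $N(T)$ count its irregular nodes. Apply H\"older's inequality across levels, with exponent $C(j+1)^2$ for the length $2^j\ell_1$. Since $\ell_1$ is large, \eqref{irr} gives $\E e^{40N(T)}\le2^{|T|}$. There are at most $4^k$ trees with a given root and $k$ nodes. By the Borel--Cantelli lemma, for large $n$ every tree satisfies $N(T)\le|T|/10+\log n$.

There are at most $C\log n$ initial nodes. Counting the split nodes gives
\[
|T|\le1+2(C\varepsilon_1M+C\log n+|T|/10),
\]
so $|T|\le C\varepsilon_1M$.

\emph{Step 3.} By \eqref{range}, the blocks of $\cB$ and their ancestors up to length $\ell$ form a forest with at most $2\varepsilon_1M$ nodes. This proves (1). It also shows that the code lies in a list of at most $e^{C\varepsilon_1M}$ candidates, and this list does not depend on the environment.

For a fixed candidate, (2) fails with probability at most $2^{|\cB|}e^{-\varepsilon\varepsilon'M}$, by Lemma~\ref{labels}. By \eqref{irr}, (3) fails with probability at most $e^{-2M}$ if its constant is large; the initial intervals have total length at most $P^2\ell\le M$. These bounds are summable over the candidates, $M$ and $n$.
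\end{proof}

\subsection{The entropy--energy inequality}
Fix an environment, $n$, $M$ and a code as in Lemma~\ref{codes}. Let $\Xi$ be the set of frequencies with these data, and let $\xi$ be a random element of $\Xi$. In the rest of this section and in the next, the environment stays fixed.

Given a power of two $L\in[s,\ell]$, a \emph{window} is a dyadic interval of length $L$ that lies in a short leaf and contains a block of $\cB$. Let $\cB_0$ be the set of blocks of $\cB$ in short leaves. For $B\in\cB_0$ in the window $[a,b)$, put
\[
\cG_B=\sigma(\Gamma_k:\ b_B\le k\le b,\ s\mid k).
\]
Let $h_B$ be the entropy of the conditional law of $\Delta(B)$ given $\cG_B$. It is a $\cG_B$-measurable random variable.

\begin{lemma}\label{branch}
There is a constant $C_0$ such that, for any law of $\xi$ on $\Xi$, some choice of $L$ satisfies
\[
\sum_{B\in\cB_0}\P(h_B\ge C_0)\le CM/s .
\]
\end{lemma}

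The proof is given in Section~\ref{sec:aux}.

\begin{proof}[Proof of Theorem~\ref{quenched}]
If $\int_\Xi|\widehat\nu|^2>0$, give $\xi$ the density proportional to $|\widehat\nu|^2$ on $\Xi$. Its differential entropy is at most $H(\lfloor\xi\rfloor)\le H(\Gamma_0)+C$. Therefore
\[
\log\int_\Xi|\widehat\nu|^2\le H(\Gamma_0)+\E\log|\widehat\nu(\xi)|^2+C .
\]
Partition the root into the blocks of the short leaves and the other leaves. Reveal $\Gamma_k$ at the endpoints from right to left; the first value is $0$. Lemma~\ref{rigid}(1) gives
\[
H(\Gamma_0)\le C|T|+\sum_{B\in\cB_0}\E h_B.
\]

Given $\cG_B$, the frequency lies in an interval of length $CR_{b_B}$. The values of $\Delta(B)$ confine it to intervals of length $CR_{a_B}$ with bounded overlap. The suprema of $|\widehat\nu_B|^2$ over these intervals sum to at most $Ce^{\kappa(B)}$. By Jensen's inequality,
\[
h_B+\E\bigl[\log|\widehat\nu_B(\xi)|^2\bigm|\cG_B\bigr]\le\kappa(B)+C.
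\]
When $h_B<C_0$, the left side is also at most $C_0$. Since $|\widehat\nu|\le\prod_{B\in\cB_0}|\widehat\nu_B|$, Lemmas~\ref{codes} and~\ref{branch} yield
\[
\log\int_\Xi|\widehat\nu|^2\le C(|T|+|\cB|)+\sum_{B\in\cB_0}\P(h_B\ge C_0)\kappa(B)
\le C\varepsilon_1M+2\varepsilon s\frac{CM}{s}+\varepsilon M .
\]
After summing over codes, the frequencies with given $n$ and $M$ contribute at most $e^{(C\varepsilon-\theta)M}$ to the integral in the theorem. If $C\varepsilon\le\theta/2$, this is summable over $n$ and $M\ge c(\log n)^2$. The finitely many remaining $n$ correspond to a bounded set of frequencies.
\end{proof}

\section{Proof of the auxiliary lemma for the quenched estimate}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{branch}]
Put $q=2^s$. In each regular window we construct $2q$ nearly independent copies of the increments whose alternating sum has small entropy. We then show that each branching block adds about $s$ to this entropy.

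Let $A_B$ be the number of dyadic subintervals of a block $B$ that meet $Z$. The set $Z\cap B$ can be encoded in $C(1+A_B)$ bits. By Lemma~\ref{coding}(4), so can $\Delta(B)$. Hence
\begin{equation}\label{HB}
H(\Delta(B))\le Cs,\qquad\sum_{B\in\cB}H(\Delta(B))\le CM .
\end{equation}

\emph{Step 1. We choose $L$.}
Fix $\varpi$ in the completion $K_v$ with $0<|\varpi|_v\le1/2$. Let $\upsilon_i$, $i\in\mathbb Z$, be uniform on the unit ball of $K_v$, independent of each other and of $\xi$. Put
\[
\mathsf N(\delta)=\sum_{i:\,|\varpi|_v^i\le\delta}\varpi^i\upsilon_i.
\]
Then $|\mathsf N(\delta)|_v\le2\delta$, and increasing $\delta$ adds independent noise.

For $B\in\cB$ and a multiple $m$ of $s$, let $U_{B,m}$ list the increments $\Delta(B')$ of the blocks in $[b_B,b_B+m)$. Define
\[
f_B(m)=H\bigl(\Delta(B)\mid U_{B,m}\bigr),\qquad
g_B(m)=H\bigl(\Delta(B)\mid U_{B,m},\ \Gamma_{b_B}+\mathsf N(e^{-m}\delta_{b_B})\bigr).
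\]
Both are nonincreasing in $m$. The sum $\Psi(m)=\sum_{B\in\cB}(f_B(m)+g_B(m))$ lies in $[0,CsM]$.

Let $P'$ be an integer constant much larger than $P^2$. Put $L_0=s$, and choose powers of two with $\log_2L_i\ge qsP'L_{i-1}$ for $1\le i\le qs^2$. Let $\ell(s)$ be a power of two that is at least $P^2L_{qs^2}$. By the pigeonhole principle, there is $i$ such that $L=L_i$ and $L'=P'L_{i-1}$ satisfy
\begin{equation}\label{pig}
\Psi(L')-\Psi(P'L)\le\frac{CM}{qs},\qquad L'\cdot\#\{\text{windows}\}\le\frac{2M}{qs}.
\end{equation}
The second inequality holds because $n_j$ is nonincreasing, so there are at most $2n_{\log_2L}\le2M/\log_2L$ windows.

By Lemma~\ref{codes}(3), the non-regular windows contain at most $CM/s$ blocks. We may discard them.

\emph{Step 2. We bound two mutual informations.}
Let $W=[a,b)$ be a regular window, and put $a'=a-P^2L$. Let $a^*$ minimize $\delta_k$ over the multiples of $s$ in $[a-PL,b]$. By \eqref{reg} and the choice of $P$,
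\begin{equation}\label{astar}
a^*\le a,\qquad\delta_{a'}\le e^{-\chi_*P^2L/4}\delta_{a^*}.
\end{equation}
Note that $[a',b)\subset\mathcal N$. Let $U$ and $V$ list the block increments in $[a^*,b)$ and $[a',a^*)$ respectively. Put
\[
\zeta_0=\Gamma_b+\mathsf N(e^{-L'}\delta_{a^*}),\qquad\zeta_1=\Gamma_b+\mathsf N(\delta_{a'}),\qquad
\iota_W=I(U;\zeta_1\mid\zeta_0)+I(U;V\mid\zeta_0).
\]

Since $\zeta_0$ is $\zeta_1$ plus independent noise, the first term equals $H(U\mid\zeta_0)-H(U\mid\zeta_1)$. Expand both entropies block by block from the right. Given the increments in $[b_B,b)$, observing $\Gamma_b$ with noise is the same as observing $\Gamma_{b_B}$ with that noise. We have $\delta_{a^*}\le\delta_{b_B}$ and $\delta_{a'}\ge e^{-P'L}\delta_{b_B}$. So a block $B\in\cB$ with $b-b_B\ge L'$ contributes at most $g_B(L')-g_B(P'L)$. The other blocks contribute at most $CL'$ in total.

The second term is at most $I(U;V)+I(\zeta_0;V\mid U)$. Expand $I(U;V)=H(V)-H(V\mid U)$ in the same way. A block $B\in\cB$ with $a^*-b_B\ge L'$ contributes at most $f_B(L')-f_B(P'L)$, and the others contribute at most $CL'$ in total. Given $U$, the variable $\zeta_0$ is a translate of $\Gamma_{a^*}+\mathsf N(e^{-L'}\delta_{a^*})$, which lies in a ball of radius $C\delta_{a^*}$. Comparing differential entropies gives $I(\zeta_0;V\mid U)\le CL'$.

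Each block lies in $[a',b)$ for at most $C$ windows. So \eqref{pig} gives
\begin{equation}\label{iota}
\sum_W\iota_W\le\frac{CM}{qs}.
\end{equation}

\emph{Step 3. We construct the copies.}
Condition throughout on $\zeta_0$, and start with a sample $(U_1,V_1,\zeta_1)$. Keep $\zeta_1$ and resample $(U,V)$, obtaining $(U_2,V_2)$. Then keep $V$ and resample $(U,\zeta_1)$, obtaining $(U_3,V_3)$ with $V_3=V_2$. Continue alternately up to $(U_{2q},V_{2q})$. Each resampling uses the conditional law given $\zeta_0$ and the variable kept, so every stage has the original joint law. By the Markov property,
\begin{equation}\label{TC}
\sum_{j=1}^{2q}H(U_j\mid\zeta_0)-H(U_1,\dots,U_{2q}\mid\zeta_0)\le q\,\iota_W .
\end{equation}

Write $\Delta_j$ for the increments of the $j$th copy, and put
\[
S=\sum_{j=1}^{2q}(-1)^{j-1}\Delta_j[a^*,b).
\]
By \eqref{Gamma}, $\Delta[a^*,b)+\Delta[a',a^*)=\zeta_1+O(\delta_{a'})$ in $K_v$. The sum therefore telescopes:
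\[
S=\Delta_{2q}[a',a^*)-\Delta_1[a',a^*)+O(q\delta_{a'}).
\]
By \eqref{Liou} and \eqref{astar}, distinct values of $S$ are much more than $q\delta_{a'}$ apart. So $S$ is determined by $V_1$ and $V_{2q}$, and
\begin{equation}\label{upper}
H(S)\le2H(V).
\end{equation}

\emph{Step 4. We bound $H(S)$ from below.}
Choose a constant integer $C_2$ with $qR_k\le R_{k+C_2s}$ for all $k$. For a block $B\in\cB_0$ in $W$, put
\[
B^+=[a_B-C_2s,b_B)\cap[a^*,b),\qquad X_B=\sum_j(-1)^{j-1}\psi\Delta_j(B^+).
\]
Let $\cF_B$ be generated by $\zeta_0$ and the block increments of all copies in $[b_B,b)$. By \eqref{Gamma}, $\psi S$ is the sum of an $\cF_B$-measurable term, of $X_B$, and of an error $O(R_{a_B})$. Also $|X_B|\le CR_{b_B+C_2s}$. Hence
\[
H(X_B;R_{a_B}\mid\cF_B)\le H(\psi S;R_{a_B}|R_{b_B+C_2s})+C.
\]
These ranges of scales overlap at most $C_2+1$ times. By \eqref{upper} and \eqref{HB}, summing over the blocks of $\cB_0$ in all regular windows gives
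\begin{equation}\label{sumX}
\sum_BH(X_B;R_{a_B}\mid\cF_B)\le C\sum_WH(V)+C|\cB|\le CM.
\end{equation}

Consider the joint law, given $\cF_B$, of the block increments of all copies in $B^+$. We compare it with the \emph{product law}, in which each copy is conditioned only on $\zeta_0$ and on its own increments in $[b_B,b)$. Let $D_B$ be the expected relative entropy of the first law with respect to the second. The intervals $B^+$ fall into $C_2+1$ families of disjoint intervals. The chain rule, \eqref{TC} and \eqref{iota} give
\begin{equation}\label{sumD}
\sum_BD_B\le Cq\sum_W\iota_W\le CM/s.
\end{equation}

Given $\cG_B$, the variable $\zeta_0$ is independent of $\xi$. Moreover, $\psi\Delta(B^+)$ lies in an interval of length $e^{Cs}R_{a_B}$, and its $R_{a_B}$-cell determines $\Delta(B)$ up to $C$ possibilities. Choose the constant $C_0$ large. By \eqref{EQ}, on the event $h_B\ge C_0$ the conditional law given $\cG_B$ satisfies
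\[
1-Q(\psi\Delta(B^+);R_{a_B})\ge c/s.
\]
Let $\pi_j$ be the conditional probability of this event given $\zeta_0$ and the increments in $[b_B,b)$, evaluated at the $j$th copy. Since $Q$ is convex in the law, the $j$th factor of the product law has $1-Q\ge c\pi_j/s$.

Each $\pi_j$ has mean $\P(h_B\ge C_0)$. So $\sum_j\pi_j\ge2q/s$ with probability at least $\P(h_B\ge C_0)-1/s$. In that case \eqref{KR} shows that, under the product law, each $R_{a_B}$-cell of $X_B$ has mass at most $Cs2^{-s/2}$.

By Pinsker's inequality, the two laws are within total variation $1/2$, except with probability $2D_B$. When both events occur, half of the true law of $X_B$ is dominated by its product law. Its entropy at scale $R_{a_B}$ is then at least $\frac12\log(2^{s/2}/Cs)\ge s/10$. Thus
\[
H(X_B;R_{a_B}\mid\cF_B)\ge\frac s{10}\Bigl(\P(h_B\ge C_0)-\frac1s-2D_B\Bigr).
\]
Sum over $B$ and use \eqref{sumX}, \eqref{sumD} and $|\cB|\le M$. This proves Lemma~\ref{branch}.
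\end{proof}

\section{Proof of Theorem \ref{main} and its corollary}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\theta$ from Theorem~\ref{annealed}, and then the labels from Theorem~\ref{quenched}. Let $\widetilde\mu$ be the law of the series in Lemma~\ref{model}(2) given the environment. Then $\mu=\E\widetilde\mu$ and $|\widehat{\widetilde\mu}|^2=|\widehat\nu|^2G$.

Let $\Omega_k$ be the event that the integral in Theorem~\ref{quenched} is at most $k$, and put $\mu_k=\E[\mathbf 1_{\Omega_k}\widetilde\mu]$. By the Cauchy--Schwarz inequality,
\[
|\widehat\mu_k(\xi)|^2\le\E\bigl[\mathbf 1_{\Omega_k}|\widehat\nu(\xi)|^2e^{-\theta A(\xi)}\bigr]\ \E\bigl[G(\xi)e^{\theta A(\xi)}\bigr].
\]
Integrating gives $\int|\widehat\mu_k|^2\le Ck$, so $\mu_k$ is absolutely continuous. Since $\P(\Omega_k)\to1$, the measures $\mu_k$ increase to $\mu$. Hence $\mu$ is absolutely continuous.
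\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Without exact overlaps, $h=-\sum_ip_i\log p_i$, which gives (1). For (2), take $p_i=|r_i|^\alpha$, where $\alpha>1$ solves $\sum_i|r_i|^\alpha=1$. Then $h=\alpha\chi>\chi$, so the attractor carries an absolutely continuous probability measure.
\end{proof}

\end{document}
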